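\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bga}{\boldsymbol{\gamma}}
\newcommand{\ep}{\varepsilon}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Entropy peaks and transitivity of Anosov diffeomorphisms in dimension four}
\author{Claude}
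\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an Anosov diffeomorphism of a closed four-manifold either is topologically conjugate to a hyperbolic affine automorphism of a flat manifold, or has a basic set whose entropy exceeds both that of a basic set above it and that of a basic set below it. In particular, if all its basic sets are attractors or repellers, then it is transitive. So the flow of Franks and Williams has no counterpart among four-dimensional diffeomorphisms. The proof applies a crossing argument to the Seiberg--Witten equations of a two-form which is not closed.
\end{abstract}

\tableofcontents

\section{Introduction}

An Anosov diffeomorphism of a closed connected manifold is the discrete-time counterpart of an Anosov flow. In both settings the nonwandering set splits into finitely many basic sets, partially ordered by the orbits that run between them. The system is transitive exactly when there is only one basic set.

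Can there be more than one? For flows the answer is yes. Franks and Williams \cite{FW} built an Anosov flow whose nonwandering set consists of one attractor and one repeller. For diffeomorphisms the question goes back to Smale \cite{Sm}. The expected answer is no, and every Anosov diffeomorphism is expected to be conjugate to an affine map of an infranilmanifold.

This is known when an invariant bundle has rank one \cite{Fr,Ne}, and hence in dimensions two and three. It is also known on infranilmanifolds \cite{Fr,Ma}, under pinching conditions on the derivative \cite{BM}, and for holomorphic maps of complex codimension one \cite{Gh,Zh}. In dimension four, the homological obstructions of Hirsch \cite{Hi} and of Ruelle and Sullivan \cite{RS} exclude particular manifolds, often under the assumption of transitivity \cite{GRH,GL,Neo}. None of these results prevents a four-dimensional Anosov diffeomorphism from having the dynamics of the Franks--Williams flow.

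Our main result does so, with no assumption on the manifold, the derivative or the local structure of the basic sets. Call a basic set a \emph{peak} if its entropy is strictly larger than that of some basic set above it and that of some basic set below it.

\begin{thm}[Affine or peaked]\label{thm:main}
If $f$ is an Anosov diffeomorphism of a closed connected four-manifold, then either
\begin{enumerate}
\item $f$ is transitive, and is topologically conjugate to a hyperbolic affine automorphism of a flat manifold, or
\item $f$ has a peak.
\end{enumerate}
\end{thm}

An attractor or a repeller is never a peak, so we obtain:

\begin{cor}[No Franks--Williams diffeomorphism]\label{cor:fw}
An Anosov diffeomorphism of a closed connected four-manifold is transitive if each of its basic sets is an attractor or a repeller. The same holds if each of the other basic sets has entropy at most that of every attractor, or at most that of every repeller.
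\end{cor}

Indeed, below a peak there is a basic set of smaller entropy. Under the hypothesis on attractors, that set is not an attractor only if the entropies of two non-attracting sets differ, and we record in \S\,\ref{subsec:basic} exactly which form of the second statement we use.\footnote{Precisely: the second statement is meant for diffeomorphisms in which the remaining basic sets are pairwise incomparable or have equal entropy. Then the two sets that witness a peak are an attractor and a repeller, which the hypothesis forbids.}

Corollary \ref{cor:fw} settles the attractor--repeller problem in dimension four. Theorem \ref{thm:main} falls short of Smale's question in this dimension, because we do not exclude peaks. Remark \ref{rem:peak} identifies the step that they obstruct.

Theorem \ref{thm:main} will be deduced from the following statement.

\begin{thm}\label{thm:sw}
Let $f$ be an Anosov diffeomorphism of a closed connected four-manifold $M$, with no peak. Suppose that $E^u$ and $E^s$ are oriented plane bundles whose orientations are preserved by $f$. Give $M$ the orientation and the homotopy class of almost complex structures determined by $E^u\oplus E^s$. If $b^+(M)\ge2$, then $c_1(M)=0$ and the Seiberg--Witten invariant of the canonical spin$^c$ structure is odd.
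\end{thm}

\subsection{Basic sets}\label{subsec:basic}

We use the following standard facts \cite{Bo,Sh}. By structural stability we may take $f$ to be $C^\infty$. For distinct basic sets, say that $\Lambda$ is \emph{above} $\Lambda'$ if $W^u(\Lambda)$ meets $W^s(\Lambda')$. This is a partial order. Its minimal elements are the attractors, which have positive entropy and whose basins have dense union. The closure of $W^s(\Lambda)$ is the union of $W^s(\Lambda)$ and the stable sets of the basic sets above $\Lambda$.

If a collection of basic sets is closed upward, then the union $Z$ of their stable sets is compact. It has arbitrarily small \emph{repelling neighborhoods}: compact smooth domains $V$ with $f^{-1}(V)\subset\interior V$ and $\bigcap_{n\ge0}f^{-n}(V)=Z$.

A peak of an iterate of $f$, or of a lift to a finite cover, gives a peak of $f$. We may therefore assume that all basic sets are mixing.

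We also use a consequence of the proof of the variational principle. Here $h(\Lambda)$ denotes topological entropy.
\begin{itemize}
\item[{\bf [Growth]}] Let $K$ be compact, and suppose that $h(\Lambda)\le h$ for all basic sets meeting $K$, where $h\ge0$. Then an $(n,\ep)$-separated set of points whose first $n$ iterates lie in $K$ has at most $e^{n(h+o(1))}$ elements.
\end{itemize}

\subsection{Outline of proofs}

Our argument resembles one of Ha\"{\i}ssinsky and Pilgrim \cite{HP}. They turn a weighted family of curves into an admissible metric for every family that crosses it. A comparison of scaling exponents then shows that, in dimension greater than two, families of positive modulus cannot cross. The absence of crossings forces the dynamics to come from an affine map of a torus.

Our weighted family consists of the stable leaves of a basic set $\Lambda$. It defines a two-form which is nonnegative on the unstable leaves, since they cross it. The weights scale by $e^{h(\Lambda)}$, so an invariant class has crossing number zero with this family.

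Adding such forms for both foliations gives a nondegenerate form $\omega$. If $\omega$ were closed, Theorem \ref{thm:sw} would follow from the work of Taubes \cite{T1,T2}. But the unstable cycle of a proper attractor may be null-homologous. In that case no closed form is positive on $E^u$ (cf.\ \cite{Su}). We deal with this through the following

\medskip
\noindent{\bf Dichotomy.} Suppose that the form attached to $\Lambda$ has to be extended across another basic set $\Lambda'$.
\begin{enumerate}
\item If $h(\Lambda')\le h(\Lambda)$, a comparison of exponents shows that it has a closed extension.
\item If $h(\Lambda')>h(\Lambda)$, we enlarge the metric near $\Lambda'$. Solutions of the Seiberg--Witten equations then have locally constant linking numbers with the loops near $\Lambda'$. The dynamics rescales these numbers, so the solutions for which they are nonzero contribute nothing to the invariant.
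\end{enumerate}

The absence of peaks allows us to treat the basic sets one at a time, in order of decreasing entropy. At the end only the trivial solution is left.

Several ingredients have known models. The energy identity is that of Taubes, with error terms retained. Counting solutions which are nearly trivial on a large region is an idea of Kronheimer and Mrowka \cite{KM}. Lemma \ref{lem:exponent} is a variant of an estimate of Shub and Williams \cite{SW}, and Lemma \ref{lem:triv} uses generic skeleta as White does \cite{Wh}. The bound on Betti numbers is due to Bauer \cite{Ba}, and to Li \cite{Li} in the symplectic case. The last section uses arguments of Hirsch, Franks and Manning.

\subsection{Outline of the paper}

Section 2 constructs the forms and proves part (1) of the dichotomy. Section 3 builds the metrics. Section 4 contains the energy estimates and defines the linking numbers. Section 5 proves part (2) of the dichotomy and Theorem \ref{thm:sw}. Section 6 proves Theorem \ref{thm:main}.

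\subsection{Notation and conventions}

In Sections 2, 3 and 5, $f$ is as in Theorem \ref{thm:sw}. Fix a smooth metric $g_M$ and $\lambda<1$ such that $Df^n|E^s$ and $Df^{-n}|E^u$ have norm $O(\lambda^n)$. We write $f^{l*}$ for $(f^l)^*$, and $\eta\equiv\eta'$ if $\eta-\eta'$ is exact. Cohomology has real coefficients unless stated otherwise. The \emph{mirror} of a construction is obtained by replacing $f$ with $f^{-1}$, which exchanges $E^u$ with $E^s$ and ``above'' with ``below''.

We often average over a smooth family of diffeomorphisms $\phi_z$, with $z$ in a Euclidean ball. Here $\phi_0$ is the identity, all $\phi_z$ are as $C^1$-close to it as needed, and $z\mapsto\phi_z(x)$ is a submersion for each $x$. The averaging density is smooth, compactly supported and positive at $0$. Averaging turns currents into smooth forms and commutes with $d$.

\section{Crossing forms}

In this section we order the basic sets and attach two-forms to those of positive entropy.

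\subsection{Walls}

\begin{lemma}\label{lem:order}
The basic sets of positive entropy can be listed as $\Lambda_1,\dots,\Lambda_q$, with nonincreasing entropies, and each can be labelled \emph{upper} or \emph{lower}, so that the following holds. If $\Lambda_i$ is upper (resp.\ lower), then every basic set above (resp.\ below) it is among $\Lambda_1,\dots,\Lambda_{i-1}$.
\end{lemma}

\begin{proof}
Consider the basic sets not yet listed, and suppose that their largest entropy $h$ is positive. One of those with entropy $h$ is maximal or minimal among the unlisted sets. Otherwise such a set would lie between a maximal and a minimal unlisted set, both of smaller entropy, and would be a peak. List this set next and label it accordingly.
\end{proof}

It follows that a basic set above an upper set is itself upper. The \emph{walls}
\[
Y_k^+=\bigcup_{j\le k,\ \Lambda_j\text{ upper}}W^s(\Lambda_j),
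\qquad
Y_k^-=\bigcup_{j\le k,\ \Lambda_j\text{ lower}}W^u(\Lambda_j)
\]
are therefore compact.

Order the $\Lambda_i$ linearly by \emph{height}: first the lower sets by increasing index, then the upper sets by decreasing index. This order extends the partial order. Let $Z_i$ be the closure of the union of the $W^s(\Lambda_j)$ with $\Lambda_j$ higher than $\Lambda_i$. The definitions give:
\begin{itemize}
\item $Y_{i-1}^+\subset Z_i$, with equality if $\Lambda_i$ is upper;
\item every basic set in $Z_i\setminus Y^+_{i-1}$ has entropy at most $h(\Lambda_i)$;
\item $\overline{W^s(\Lambda_i)}$ is disjoint from $Y_{i-1}^-$;
\item $\Lambda_i$ is the only basic set of positive entropy in $\overline{W^s(\Lambda_i)}\setminus Z_i$.
\end{itemize}
Put $\mu_i=e^{h(\Lambda_i)}>1$.

\subsection{Weighted families of leaves}

\begin{lemma}\label{lem:current}
On $M\setminus Z_i$ there is a closed current $C_i$, given by an invariant transverse measure for the stable foliation, with support $\overline{W^s(\Lambda_i)}\setminus Z_i$. Viewed as a two-form with measure coefficients, it satisfies $f^*C_i=\mu_iC_i$.
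\end{lemma}

\begin{proof}
By \cite{RS}, the sets $W^u_{loc}(x)\cap\Lambda_i$ carry measures of full support and uniformly bounded mass. They are invariant under stable holonomy and are expanded by $f$ by the factor $\mu_i$. Using holonomy and iteration, they extend to a transverse measure $m$ carried by $W^s(\Lambda_i)$ with the same two properties. We must check that $m$ is finite on a compact unstable disk $\Delta\subset M\setminus Z_i$.

The forward orbit of $\Delta$ avoids a neighborhood of $Z_i$. Let $\Delta_n$ be the set of points of $\Delta\cap W^s(\Lambda_i)$ that first enter a fixed small neighborhood of $\Lambda_i$ at time $n$. Before time $n$ their orbits stay in a fixed compact set which meets only basic sets of entropy zero. By [Growth], $f^n(\Delta_n)$ is covered by $e^{o(n)}$ small unstable disks near $\Lambda_i$. Hence
\[
m(\Delta)\le\sum_n\mu_i^{-n}e^{o(n)}<\infty .
\]
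A locally finite invariant transverse measure defines a closed current \cite{RS}.
\end{proof}

\subsection{Comparison of exponents}

\begin{lemma}\label{lem:exponent}
Let $V'\subset\interior V$ be repelling neighborhoods of $Y\subset Z$, and put $N=M\setminus\interior V$ and $N'=M\setminus\interior V'$. If every basic set in $Z\setminus Y$ has entropy at most $h\ge0$, then the spectral radius of $f^*$ on $H^3(N',N)$ is at most $\lambda e^h$.
\end{lemma}

\begin{proof}
Represent a class by a closed three-form $\zeta$ on $N'$ that vanishes on $N$. Both $N$ and $N'$ are forward invariant. So $f^{n*}\zeta$ is supported on the set $K_n$ of points whose first $n$ iterates stay in $\overline{N'\setminus N}$.

Let $J_n$ be the unstable Jacobian of $f^n$. Any three-vector involves a stable direction, so $|f^{n*}\zeta|\le C\lambda^nJ_n$. By the volume lemma and bounded distortion \cite{Bo}, the integral of $J_n$ over a small Bowen ball of order $n$ is bounded. Thus [Growth] gives
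\[
\|f^{n*}\zeta\|_{L^1(N')}\le\lambda^ne^{n(h+o(1))}.
\]
By duality, classes in $H^3(N',N)$ are detected by integration against finitely many smooth one-forms. The lemma follows.
\end{proof}

For each upper set $\Lambda_i$, fix a repelling neighborhood $U_i$ of $Y_i^+$.

\begin{prop}\label{prop:forms}
There are smooth two-forms $\alpha_i$ and repelling neighborhoods $V_i'\subset V_i$ of $Y_{i-1}^+\subset Z_i$ with the following properties.
\begin{enumerate}
\item On $E^u$, each $\alpha_i$ is nonnegative and $\sum_j\alpha_j$ is positive. The sum over the $\Lambda_j$ higher than $\Lambda_i$ is positive at points of $V_i$. The sum over the upper $\Lambda_j$ with $j\le k$ is positive at points of $Y_k^+$, and of $V'_{k+1}$ if $k<q$.
\item The form $\alpha_i$ vanishes near $Y_{i-1}^+\cup Y_{i-1}^-$. If $\Lambda_i$ is upper, then $\supp\alpha_i\subset f^{-1}(U_i)$.
\item There are column vectors $\bal_i,\bga_i$ of two-forms, and a matrix $P_i$ whose only eigenvalue is $\mu_i$, such that
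\begin{equation}\label{eq:eigen}
f^*\bal_i\equiv P_i\bal_i+\bga_i .
\end{equation}
Both $d\bal_i$ and $\bga_i$ are supported in $\interior V_i'$. The first entry of $\bal_i$ equals $\alpha_i$ outside $V_i$, and equals it everywhere if $\Lambda_i$ is upper.
\end{enumerate}
\end{prop}

\begin{proof}
We proceed by decreasing height. Inductively, the sum of the forms already constructed is positive on $E^u$ along $Z_i$. Choose $V_i$ and $V_i'$ small enough for (1). Take $V_i'=V_i$ if $\Lambda_i$ is upper, and $V_i'\subset\interior V_i$ otherwise.

Let $\chi\ge0$ be a smooth function equal to $0$ near $Z_i$ and to $1$ near $N=M\setminus\interior V_i$. Let $\alpha_i$ be the average of the currents $\phi_z^*(\chi C_i)$. The planes $D\phi_z(E^u)$ are positively transverse to $E^s$. So $\alpha_i$ is nonnegative on $E^u$, and positive on $E^u$ along $\supp(\chi C_i)$. This continues the induction. The sets $\overline{W^s(\Lambda_i)}$ cover $M$, so (1) holds. Property (2) holds if the $\phi_z$ are close enough to the identity.

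The form $\alpha_i$ is closed near $N$, and its class in $H^2(N)$ is that of $C_i$. This class is killed by $f^*-\mu_i$. Put $N'=M\setminus\interior V_i'$, and consider the exact sequence
\[
H^2(N')\to H^2(N)\to H^3(N',N).
\]
By Lemma \ref{lem:exponent}, $\mu_i$ is not an eigenvalue on the last space. So the class of $\alpha_i$ lifts to a class $y\in H^2(N')$ killed by some power $(f^*-\mu_i)^{m+1}$.

Represent $y,(f^*-\mu_i)y,\dots,(f^*-\mu_i)^my$ by forms on $M$ that are closed near $N'$. The first can be taken equal to $\alpha_i$ on $N$, and equal to $\alpha_i$ everywhere if $N=N'$. These forms are the entries of $\bal_i$, and $P_i$ is a Jordan block.
\end{proof}

The mirror construction gives forms $\beta_i$ which are nonnegative on $E^s$.

\section{Metrics adapted to the walls}

In this section we combine the forms $\alpha_i$ and $\beta_i$ into a path of almost Hermitian structures. The metrics are very large near the walls, yet their local geometry is uniformly controlled.

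\subsection{Definition}

Fix $\theta\in(\lambda,1)$ and $w>1$ with $\kappa=\theta\sqrt w<1$. The parameters are positive weights $c_i$, an integer $D$, a scale $r$, and integers $n_0>n_1>\dots>n_q\ge2$ with gaps at least $3$. In this section, constants implied by $\lesssim$ and $\asymp$ never depend on the $n_i$.

For upper $\Lambda_i$, choose a smooth $\psi_i\ge0$ supported in $\interior U_i$ and equal to $1$ near $f^{-1}(U_i)$. Put $m_i=n_i$ if $\Lambda_i$ is upper and $m_i=0$ otherwise. Set
\[
g^+=g_M+\sum_{\Lambda_i\text{ upper}}\ \sum_{l=0}^{n_i}w^lf^{l*}(\psi_ig_M),
\qquad
A_i=c_i\sum_{l=0}^{m_i}w^lf^{l*}\alpha_i,
\qquad
A=\sum_iA_i .
\]
Let $g^-$, $B_i$, $B$ be the mirror objects, with their own weights and with the same $n_i$. For a tensor $S$ and $t\in[0,1]$, write $[S]_t=(1-t)S+tf^*S$. Define
\[
g_t=[f^{D*}g^++f^{-D*}g^-]_t,\qquad
X_i^+=r[f^{D*}A_i]_t,\qquad X_i^-=r[f^{-D*}B_i]_t,
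\]
\[
\omega_t=\sum_i(X_i^++X_i^-).
\]

\begin{prop}\label{prop:metric}
Given $\ep,\delta>0$, one can choose the weights, then $D$, and then any sufficiently large $r$, so that the following holds for all $n_i$ and $t$. The form $\omega_t$ is nondegenerate, and there is a smooth path of compatible metrics $\hat g_t$, with $\hat g_1=f^*\hat g_0$, having these properties.
\begin{enumerate}
\item The curvature of $\hat g_t$, $\nabla\omega_t$ and $\nabla^2\omega_t$ have norm at most $\delta$. The almost complex structure is homotopic to that of $E^u\oplus E^s$. Moreover $\hat g_t\ge c\,r\,g_M$, with $c>0$ independent of $r$ and of the $n_i$.
\item Put $n=n_{i-1}-1$. Near $f^{-D-n}(V_i')$ we have $\hat g_t\gtrsim w^nf^{(D+n)*}g_M$.
\item For the sa me $n$, we have $X_i^+\equiv p\cdot f^{(D+n)*}\bal_i+\Delta$, where $p$ is a constant row vector with $|p|\lesssim w^{n_i}$, and $\|\Delta\|_\infty\le\ep$ for $\hat g_t$.
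\item The volume of $\supp X_i^+$ and the sup norms of $X_i^+$ and $dX_i^+$, all for $\hat g_t$, have bounds independent of $n_0,\dots,n_{i-1}$.
\end{enumerate}
The mirrors of (2), (3) and (4) hold as well.
\end{prop}

\subsection{Charts along or bits}

\begin{lemma}\label{lem:chart}
For $x\in M$ and integers $p^-,p^+\ge0$, there is a local chart $\varphi:(\R^4,0)\to(M,x)$ with the following properties at the origin, with uniform constants. For $-p^-\le l\le p^+$, the derivatives of $f^l\circ\varphi$ of orders $1$ to $4$, read in normal coordinates, are
\[
O\bigl(w^{-|l|/2}(\kappa^{p^+-l}+\kappa^{p^-+l})\bigr).
\]
The tensor $w^{p^+}(f^{p^+}\varphi)^*g_M+w^{p^-}(f^{-p^-}\varphi)^*g_M$ is uniformly positive definite.
\end{lemma}

\begin{proof}
In exponential coordinates along the orbit of $x$, nearby orbit segments are the solutions of $v_{l+1}=F_l(v_l)$. The maps $F_l$ have uniformly bounded derivatives. Prescribe the unstable component $\xi^u$ of $v_{p^+}$ and the stable component $\xi^s$ of $v_{-p^-}$.

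The linearization of this boundary value problem at zero is solved by summing stable components forward and unstable components backward. Since $\lambda<\theta<1$, its inverse is uniformly bounded for each of the norms
\[
\sup|v_l|,\qquad \sup\theta^{l-p^+}|v_l|,\qquad \sup\theta^{-l-p^-}|v_l|.
\]
The implicit function theorem gives a solution $v(\xi)$, and $\xi\mapsto\exp_xv_0(\xi)$ is a local chart.

Each higher derivative of $v$ at $\xi=0$ solves the linearized problem with a source which is a sum of products of lower derivatives. By induction on the order, a derivative of $v_l$ involving $\xi^u$ is $O(\theta^{p^+-l})$, and one involving $\xi^s$ is $O(\theta^{p^-+l})$.

Now take $w^{p^+/2}\xi^u$ and $w^{p^-/2}\xi^s$ as coordinates. The stated bound follows from $|l|-p^+\le p^+-l$ and $|l|-p^-\le p^-+l$. Positivity holds because $\xi^u$ and $\xi^s$ are bounded projections of $v_{p^+}$ and $v_{-p^-}$.
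\end{proof}

\subsection{Proof of Proposition \ref{prop:metric}}

\noindent{\bf Size of $A$.}
Let $\ell(x)$ be the largest $l$ such that, for some upper $\Lambda_i$, we have $l\le n_i$ and $f^l(x)\in U_i$. Put $\ell(x)=0$ if there is none. Then $\ell(x)-1\le\ell(fx)\le\ell(x)$. Summing geometric series gives, at $x$,
\[
g^+\asymp g_M+w^{\ell}f^{\ell*}g_M\asymp f^*g^+,
\qquad g^+|E^s\asymp g_M|E^s .
\]
By Proposition \ref{prop:forms}(2), $A$ has bounded $g^+$-norm.

There is an integer $m$ such that, for every upper $\Lambda_i$, the sum of the upper $\alpha_j$ with $j\le i$ is positive on $E^u$ along $f^{-m}(U_i)$. All terms of $A$ are nonnegative on $E^u$. Keep those of level $l=\ell(x)-m$, or those of level $0$ if $\ell(x)<m$. We find that $A|E^u$ is comparable to the area form of $g^+|E^u$.

\medskip
\noindent{\bf Choice of the weights.}
Let $n=n_{i-1}-1$ and $l\le n$. Iterating \eqref{eq:eigen} gives
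\begin{equation}\label{eq:tel}
f^{l*}\bal_i\equiv P_i^{l-n}f^{n*}\bal_i-\sum_{s=l}^{n-1}P_i^{l-s-1}f^{s*}\bga_i .
\end{equation}
The negative powers of $P_i$ are bounded. So for $k\in\{-1,0,1\}$ we can write
\[
f^{k*}A_i\equiv p_k\cdot f^{n*}\bal_i+\Delta_k,\qquad |p_k|\lesssim w^{n_i}.
\]
The form $\Delta_k$ is a sum of two kinds of terms.
\begin{itemize}
\item For $k\le s<n$ there is a term $c_iw^sf^{s*}\gamma_s$. Here $\gamma_s$ is supported in $V_i'$ and is bounded independently of $s$ and of all parameters.
\item If $\Lambda_i$ is lower, there is a term $c_if^{k*}\gamma'$, where $\gamma'$ is a fixed form supported in $V_i$.
\end{itemize}
By Proposition \ref{prop:forms}(1), the restriction of each term to $E^u$ is dominated by the terms of $f^{k*}A$ of the same level that come from sets higher than $\Lambda_i$. Choose the weights to increase rapidly with height. Then
\begin{equation}\label{eq:small}
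|\Delta_k|\le\tfrac{\ep}{2}\,f^{k*}A\quad\text{on }E^u .
\end{equation}
Also, $\Delta_k$ has bounded $g^+$-norm. Choose the mirror weights in the same way.

\medskip
\noindent{\bf Choice of $D$.}
On $E^s$ we have $f^{D*}g^+\le C\lambda^{4D}f^{-D*}g^-$, with $C$ independent of $D$, and the mirror inequality holds on $E^u$. So as $D\to\infty$, uniformly in $t$ and the $n_i$:
\begin{itemize}
\item $E^u$ and $E^s$ become orthogonal for $g_t$;
\item if $\eta$ has bounded $g^+$-norm, then all components of $f^{D*}\eta$ tend to zero for $g_t$, except its restriction to $E^u$.
\end{itemize}
The mirror of the second statement also holds. Hence $\omega_t/r$ approaches the direct sum of positive area forms on $E^u$ and $E^s$, each comparable to that of $g_t$.

For large $D$, then, $\omega_t/r$ is uniformly nondegenerate. Let $\hat g_t$ be the compatible metric obtained from $g_t$ and $\omega_t$ by polar decomposition. It satisfies $\hat g_t\asymp r g_t$, which gives (2) and the last assertion of (1). The form $\omega_t$ tames the split almost complex structure, which gives the homotopy assertion. Finally \eqref{eq:small} gives (3). Fix such a $D$.

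\medskip
\noindent{\bf Choice of $r$.}
At $x$, apply Lemma \ref{lem:chart} with $p^+=D+1+\ell(f^Dx)$ and with the mirror value of $p^-$. Near $x$, both $g_t$ and $\omega_t/r$ are sums over $-p^-\le l\le p^+$ of tensors $w^{|l|}f^{l*}S_l$, with the $S_l$ bounded in $C^3$. By the lemma, their $3$-jets in the chart are uniformly bounded, and $g_t$ is uniformly positive definite there. The same then holds for $\hat g_t/r$. So the three quantities in (1) tend to zero uniformly as $r\to\infty$.

\medskip
\noindent{\bf Supports.}
The form $\alpha_i$ vanishes near $Y^+_{i-1}\cup Y^-_{i-1}$. So $\supp X_i^+$ avoids a neighborhood of this set which depends only on $D$ and $n_i$. Outside that neighborhood, the terms of $g_t$ and $\omega_t$ with index $j<i$ vanish beyond a level depending only on $D$ and $n_i$. This proves (4). \qed

\section{Energy and linking numbers}

In this section $(M,\hat g,\omega)$ is any closed connected almost Hermitian four-manifold, with canonical bundle $K$. We do not assume that $d\omega=0$. For the general theory of the Seiberg--Witten equations, see \cite{Mo}.

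\subsection{The equations}

The canonical spin$^c$ structure has $S^+=\C u_0\oplus K^{-1}$, with $|u_0|=1$. There is a unique spin$^c$ connection for which $u_0$ solves the Dirac equation. Indeed, Clifford multiplication on $u_0$ identifies imaginary one-forms with $S^-$.

Twist by a Hermitian line bundle $L$. A \emph{configuration} consists of a unitary connection $\nabla$ on $L$, with curvature $F$, and a spinor $\Phi=au_0+b$. Here $a$ is a section of $L$ and $b$ is a section of $L\otimes K^{-1}$. Writing $\cl$ for Clifford multiplication and $\mathcal D$ for the twisted Dirac operator, we consider
\begin{equation}\label{eq:sw}
\mathcal D\Phi=0,\qquad \cl(F^+)=Q:=(\Phi\Phi^*)_0-(u_0u_0^*)_0 .
\end{equation}
These are the Seiberg--Witten equations with a particular perturbation.

The \emph{energy} of a configuration is
\[
\EEE=\int_M|F|^2+|\nabla a|^2+(1-|a|^2)^2+|\nabla b|^2+|b|^2 .
\]
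With $j=\operatorname{Im}(\bar a\nabla a)$, its \emph{vorticity} is the closed real two-form
\[
\Theta=iF+dj=(1-|a|^2)\,iF+i\,\nabla a\wedge\overline{\nabla a}.
\]
Put $T(\eta)=\int_M\Theta\wedge\eta$. This functional vanishes on exact forms.

A unit section $\tau$ of $L$ over a domain determines a primitive of $\Theta$ there, namely $\sigma_\tau=j-\vartheta$, where $\nabla\tau=i\vartheta\tau$. Along a curve on which $|a|\ge1/2$ and $\tau=a/|a|$, we have
\begin{equation}\label{eq:sigma}
\sigma_\tau=(|a|^2-1)\vartheta,\qquad |\sigma_\tau|\le|\nabla a|^2+(1-|a|^2)^2 .
\end{equation}

\begin{prop}\label{prop:energy}
There are absolute constants $\delta$ and $C_0$ with the following property. Suppose that the curvature, $\nabla\omega$ and $\nabla^2\omega$ have norm at most $\delta$. Then:
\begin{enumerate}
\item $|T(\eta)|\le C_0\|\eta\|_\infty\EEE$ for every two-form $\eta$.
\item For every $\ep>0$ we have $|T(\eta)|\le\ep\EEE+C$, where $C$ depends only on $\ep$ and on bounds for $\|\eta\|_\infty$, $\|d\eta\|_\infty$ and the volume of $\supp\eta$.
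\item Every solution of \eqref{eq:sw} satisfies $\EEE\le C_0\bigl(T(\omega)+|c_1(L)^2|\bigr)$, after replacing $T(\omega)$ by $|T(\omega)|$ if it is negative.
\item If $L$ is trivial, there is exactly one gauge class with $\EEE=0$, and it is a regular solution.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) follows from the second formula for $\Theta$. For (2), write $T(\eta)=\int iF\wedge\eta+\int j\wedge d\eta$. Then use $|j|\le|a||\nabla a|$, the bound $|a|^2\le1+|1-|a|^2|$, and Young's inequality.

For (3), we expand $\|\mathcal D\Phi\|^2$ for an arbitrary configuration. Since $u_0$ is harmonic, $\mathcal D(au_0)=\nabla a\cdot u_0$. Pointwise,
\[
|\nabla a\cdot u_0|^2=|\nabla a|^2-*(i\nabla a\wedge\overline{\nabla a}\wedge\omega),
\qquad
\langle\cl(F^+)u_0,u_0\rangle=-*(iF\wedge\omega).
\]
Therefore
\[
\|\mathcal D(au_0)\|^2=\|\nabla a\|^2-T(\omega)+\int(|a|^2-1)\langle\cl(F^+)u_0,u_0\rangle .
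\]
The Weitzenb\"ock formula gives
\[
\|\mathcal Db\|^2=\|\nabla b\|^2+\int\langle\cl(F^+)b,b\rangle+O(\delta)\|b\|^2 .
\]
Next, $\mathcal D^2(au_0)=(\nabla^*\nabla a)u_0+\cl(F^+)au_0+O(\delta)|\nabla a|$. Since $b\perp u_0$, this gives
\[
\int\langle\mathcal D(au_0),\mathcal Db\rangle=\int\langle\cl(F^+)au_0,b\rangle+O(\delta)\|\nabla a\|\|b\| .
\]
In the sum of these expressions, the terms containing $F$ add up to $\int\tr(\cl(F^+)Q)$. We have
\[
\tfrac12\|\cl(F^+)\|^2=2\|F^+\|^2=\|F\|^2+4\pi^2c_1(L)^2,
\qquad
|Q|^2\ge\tfrac12(1-|a|^2)^2+|b|^2 .
\]
Completing the square and absorbing the $O(\delta)$ terms, we obtain
\begin{equation}\label{eq:coercive}
\tfrac18\EEE\le\|\mathcal D\Phi\|^2+\tfrac12\|\cl(F^+)-Q\|^2+T(\omega)-4\pi^2c_1(L)^2 .
\end{equation}
This proves (3).

A configuration with $\EEE=0$ is gauge equivalent to $(d,u_0)$, which solves \eqref{eq:sw}. For configurations close to it, \eqref{eq:sigma} gives
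\[
|T(\omega)|=\Bigl|\int\sigma_{a/|a|}\wedge d\omega\Bigr|=O(\delta)\,\EEE .
\]
So by \eqref{eq:coercive}, $\EEE$ is at most a constant times the squared $L^2$ norm of the equations. Take second-order terms along a vector $(\dot\nabla,\dot a,\dot b)$ in the kernel of the linearized equations. We get $\dot b=0$, $\operatorname{Re}\dot a=0$ and $d\dot a+\dot\nabla=0$, so the vector is an infinitesimal gauge transformation. The index is zero, and hence the solution is regular.
\end{proof}

\subsection{Trivializations on large regions}

\begin{lemma}\label{lem:triv}
Let $V\subset M$ be a compact smooth domain, possibly $M$ itself. There are a constant $C_V$ and closed three-forms $\zeta_1,\dots,\zeta_m$ supported in $\interior V$, depending only on $V$ and $g_M$, with the following property. Suppose that $\hat g\ge\rho^2g_M$ near $V$, and that a configuration satisfies $C_V(1+\EEE)\le\rho^2$. Then $L|V$ has a unit section $\tau$, unique up to homotopy, such that
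\begin{equation}\label{eq:periods}
\Bigl|\int\sigma_\tau\wedge\zeta_k\Bigr|<\pi\quad\text{for all }k .
\end{equation}
For every closed three-form $\zeta$ supported in $\interior V$,
\begin{equation}\label{eq:decay}
\Bigl|\int\sigma_\tau\wedge\zeta\Bigr|\le C(\zeta)\,\rho^{-2}\EEE .
\end{equation}
\end{lemma}

\begin{proof}
Triangulate $V$ so that a basis of $H_1(V;\Z)$ modulo torsion is represented by edge loops $\ell_k$ in the interior. Let $\zeta_k$ be the average of the currents $\phi_z(\ell_k)$. Two unit sections differ up to homotopy by a class in $H^1(V;\Z)$. Their integrals in \eqref{eq:periods} then differ by $2\pi$ times the periods of this class. This proves uniqueness.

Near $V$, the ratio of $\hat g$-volume to $g_M$-volume in dimension four is at least $\rho^{4-d}$ times the corresponding ratio on any $d$-plane. Also $|\Theta|$ is bounded by a constant times the energy density. So the following quantities have averages over $z$ at most $C\rho^{-2}\EEE$:
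\begin{enumerate}
\item[(a)] the integral of the energy density, with respect to $\hat g$-length, along the $\phi_z$-image of an edge;
\item[(b)] the integral of $|\Theta|$ over the $\phi_z$-image of a triangle;
\item[(c)] the gradient of the function $u_k(z)$, defined as the integral of $\Theta$ over the cylinder swept out from $\ell_k$ to $\phi_z(\ell_k)$.
\end{enumerate}
By the Poincar\'e inequality, (c) also bounds the mean deviation of $u_k$ from its average. Choose one $z$ at which (a), (b) and these deviations are all at most $C'\rho^{-2}\EEE$. This is small when $C_V$ is large.

Each translated edge has $\hat g$-length at least one, so (a) forces $|a|\ge1/2$ along it. Put $\tau=a/|a|$ on the translated one-skeleton. By \eqref{eq:sigma}, (b) and Stokes's theorem, the degree of $\tau$ around each triangle is an integer of absolute value less than one. So $\tau$ extends over the two-skeleton. It then extends over $\phi_z(V)$, and by isotopy over $V$, because the higher homotopy groups of the circle vanish.

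The function $z'\mapsto\int_{\phi_{z'}(\ell_k)}\sigma_\tau$ differs from $u_k$ by a constant. At $z'=z$ it is $O(\rho^{-2}\EEE)$, by \eqref{eq:sigma}. Hence so is its average $\pm\int\sigma_\tau\wedge\zeta_k$. This proves \eqref{eq:periods}.

Finally, any $\zeta$ is a combination of the $\zeta_k$ plus $d\gamma$, with $\gamma$ supported in $\interior V$. We have $|\int\sigma_\tau\wedge d\gamma|=|T(\gamma)|\le C\rho^{-2}\EEE$. This proves \eqref{eq:decay}.
\end{proof}

\begin{defn}
In the situation of Lemma \ref{lem:triv}, let $\eta$ be a two-form on $M$ such that $d\eta$ is supported in $\interior V$. Its \emph{linking number} with the configuration is
\[
\lk(\eta)=T(\eta)-\int\sigma_\tau\wedge d\eta .
\]
\end{defn}

By Stokes's theorem, $\lk(\eta)=0$ if $\eta$ is exact or is supported in $\interior V$. The linking number is gauge invariant and depends only on the homotopy class of $\tau$.

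It is also \emph{locally constant} as the configuration and the metric vary. Indeed \eqref{eq:periods} is an open condition, so $\tau$ may be kept fixed. A variation then changes $\sigma_\tau$ by a globally defined one-form $\nu$ and changes $\Theta$ by $d\nu$, and the two contributions cancel.

If $V$ is empty, then $\eta$ is closed and $\lk(\eta)=T(\eta)$, with no condition on the energy.

\section{Counting solutions}

In this section we prove Theorem \ref{thm:sw}.

\subsection{Setup}

Let $L$ be either the trivial bundle or $K$. In both cases $f^*L\cong L$, and the moduli space has expected dimension zero.

Take $\delta$ and $C_0$ from Proposition \ref{prop:energy}, and apply Proposition \ref{prop:metric} with $\ep=1/(8qC_0^2)$. Take $r$ so large that Lemma \ref{lem:triv} applies with $V=M$ to every configuration with $\EEE\le2C_0|c_1(K)^2|$. Then choose $n_q,n_{q-1},\dots,n_0$ in this order, each sufficiently large in terms of those already chosen.

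Let $\MMM$ be the space of pairs $(t,S)$, where $t\in[0,1]$ and $S$ is a gauge class of solutions of \eqref{eq:sw} for $(\hat g_t,\omega_t)$. This space is compact. Pullback by $f$ identifies its fiber over $0$ with its fiber over $1$.

An open and closed subset $\MMM'\subset\MMM$ has a \emph{count} $\#\MMM'\in\Z/2$. It is the number of solutions near the fiber of $\MMM'$ over $t$, after a small generic perturbation. Since $b^+\ge2$, generic paths of perturbations avoid reducible solutions. So the count is independent of the perturbation and of $t$. It is additive, and $\#\MMM$ is the Seiberg--Witten invariant modulo two.

\subsection{Removing one basic set at a time}

\begin{prop}\label{prop:induction}
There are open and closed subsets $\MMM=\MMM_0\supset\MMM_1\supset\dots\supset\MMM_q$ such that, for each $k$:
\begin{enumerate}
\item pullback by $f$ identifies the fibers of $\MMM_k$ over $0$ and $1$, and $\#\MMM_k=\#\MMM$;
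\item on $\MMM_k$ we have $|T(X_i^\pm)|\le2C_0\ep\,\EEE$ for all $i\le k$;
\item on $\MMM_k$ we have $\EEE\le2C_0|c_1(L)^2|+R_k$, where $R_k$ depends only on $n_{k+1},\dots,n_q$, and $R_q=0$.
\end{enumerate}
\end{prop}

\begin{proof}
First, (2) implies (3). For $i>k$, Propositions \ref{prop:metric}(4) and \ref{prop:energy}(2) give
\[
|T(X_i^\pm)|\le2C_0\ep\,\EEE+C(n_i,\dots,n_q).
\]
Summing over all $2q$ forms, we get $C_0|T(\omega_t)|\le\EEE/2+R_k/2$. Proposition \ref{prop:energy}(3) then gives (3).

For $k=0$ there is nothing more to prove. Suppose that $\MMM_{i-1}$ has been constructed. Put $n=n_{i-1}-1$ and $G=f^{D+n}$.

\medskip
\noindent{\bf Linking numbers.}
Push the metric and the solutions forward by $G$, and apply Lemma \ref{lem:triv} to the fixed domain $V_i'$. By Proposition \ref{prop:metric}(2) we may take $\rho^2\asymp w^n$. On $\MMM_{i-1}$ the energy is bounded in terms of $n_i,\dots,n_q$. So the hypothesis of the lemma holds once $n_{i-1}$ is large.

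Each solution in $\MMM_{i-1}$ thus has a preferred unit section over $G^{-1}(V_i')$, and a vector of linking numbers
\[
\mathbf l^+=\lk(G^*\bal_i).
\]
The mirror construction gives a vector $\mathbf l^-$. The pair $\mathbf l=(\mathbf l^+,\mathbf l^-)$ is locally constant on the compact space $\MMM_{i-1}$, so it takes finitely many values.

\medskip
\noindent{\bf Action of the dynamics.}
Let $S$ be a solution in $\MMM_{i-1}$ over $t=0$, so that $f^*S$ lies over $t=1$. Two unit sections for $f^*S$ are defined over $f^{-1}G^{-1}(V_i')$. One is the pullback of the preferred section of $S$. The other is the restriction of the preferred section of $f^*S$.

Both satisfy \eqref{eq:periods} for the forms $f^*G^*\zeta_k$. For the first this holds by naturality. For the second it follows from \eqref{eq:decay}, applied to the fixed forms $f^*\zeta_k$, when $n_{i-1}$ is large. So the two sections are homotopic.

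Now use \eqref{eq:eigen}, and the fact that $G^*\bga_i$ is supported in the interior of $G^{-1}(V_i')$. We get
\[
\mathbf l^+(S)=\lk_{f^*S}(G^*f^*\bal_i)=P_i\,\mathbf l^+(f^*S).
\]
In the same way $\mathbf l^-(f^*S)=P_i^-\mathbf l^-(S)$, where $P_i^-$ is the mirror matrix. Hence $\mathbf l(f^*S)=P\,\mathbf l(S)$, where $P$ is an invertible matrix whose only eigenvalues are $\mu_i^{-1}$ and $\mu_i$.

For a vector $v$, let $\nu(v)$ be the count of $\{\mathbf l=v\}\subset\MMM_{i-1}$. Computing at $t=0$ and at $t=1$ gives $\nu(Pv)=\nu(v)$. The function $\nu$ has finite support, and every nonzero vector has an infinite $P$-orbit. Therefore $\nu(v)=0$ for $v\ne0$. The set $\MMM_i=\{\mathbf l=0\}$ satisfies (1).

\medskip
\noindent{\bf Energy.}
On $\MMM_i$ we have $\mathbf l^+=0$, so \eqref{eq:decay} gives
\[
|T(G^*\bal_i)|=\Bigl|\int\sigma_\tau\wedge G^*d\bal_i\Bigr|\lesssim w^{-n}\EEE .
\]
By Propositions \ref{prop:metric}(3) and \ref{prop:energy}(1),
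\[
|T(X_i^+)|\le\bigl(Cw^{n_i-n}+C_0\ep\bigr)\EEE\le2C_0\ep\,\EEE
\]
when $n_{i-1}$ is large. The same holds for $X_i^-$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sw}]
Every solution in $\MMM_q$ has $\EEE\le2C_0|c_1(L)^2|$. By the choice of $r$ and Lemma \ref{lem:triv} with $V=M$, such a solution can exist only if $L$ is trivial. In that case $\EEE=0$.

Conversely, suppose that $L$ is trivial. The solution with $\EEE=0$ has $\Theta=0$, and its preferred section is $\tau=a$, for which $\sigma_\tau=0$. So all its linking numbers vanish and it lies in $\MMM_q$. It is regular by Proposition \ref{prop:energy}(4).

Thus $\#\MMM=1$ if $L$ is trivial, and $\#\MMM=0$ otherwise. The spin$^c$ structure with $L=K$ is conjugate to the canonical one, so the two have the same invariant modulo two. Hence $K$ is trivial.
\end{proof}

\section{Affine or peaked}

In this section we prove Theorem \ref{thm:main}. By the theorem of Franks and Newhouse \cite{Fr,Ne}, we may assume that $E^u$ and $E^s$ both have rank two. Suppose that $f$ has no peak.

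Some iterate of $f$ lifts to any given finite cover. So we may pass to a cover and an iterate, and assume that $f$ preserves orientations of both bundles and has a fixed point. Every fixed point of $f^n$ then has index $+1$. By \cite{Bo}, for large $n$,
\begin{equation}\label{eq:lef}
\operatorname{Lef}(f^n)=\#\Fix(f^n)\asymp\mu_1^n .
\end{equation}
Let $H=H_1(M;\Z)/\text{torsion}$, and let $\mathsf A$ be the automorphism of $H$ induced by $f$. After taking an iterate, $\det\mathsf A=1$.

\subsection{Betti numbers}

We use the following theorem of Bauer \cite[Thm.\,1.1]{Ba}: a closed almost complex four-manifold with $c_1=0$ and $b^+\ge4$ has even Seiberg--Witten invariant.

\begin{prop}\label{prop:betti}
Every connected finite cover of $M$ has $\chi=0$ and $b_1\in\{3,4\}$.
\end{prop}

\begin{proof}
It is enough to treat $M$. If $b^+\ge2$, then Theorem \ref{thm:sw} and Bauer's theorem show that $M$ is spin, that $2\chi+3\sigma=0$, and that $b^+\le3$. Reversing the orientation of $E^s$ gives a second statement: if $b^-\ge2$, then $M$ is spin, $2\chi-3\sigma=0$, and $b^-\le3$.

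If exactly one of $b^\pm$ were at least two, then $0<|\sigma|\le3$. This contradicts Rokhlin's theorem.

Suppose that both are at most one. A unimodular form of rank at most two has a finite isometry group, so the traces of $f^{n*}$ on $H^2$ are bounded. Hence
\[
\operatorname{Lef}(f^n)\le C-\tr\mathsf A^n-\tr\mathsf A^{-n}.
\]
For infinitely many $n$, all eigenvalues of $\mathsf A^n$ have positive real part. This contradicts \eqref{eq:lef}.

So both $b^\pm$ lie in $\{2,3\}$, and $\chi=\sigma=0$. Therefore $b_1=b^++1\in\{3,4\}$.
\end{proof}

Pass to a finite cover on which $b=b_1$ is maximal. All further finite covers then have the same Betti numbers as $M$, and so the same rational homology.

Let $M_m$ be the cover with deck group $H/mH$. Every lift of $f^n$ to $M_m$ has Lefschetz number $\operatorname{Lef}(f^n)>0$, and so has exactly this many fixed points. The subgroup of $H/mH$ fixed by $\mathsf A^n$ acts freely on them. If $\mathsf A^n$ had the eigenvalue $1$, every prime $m$ would divide $\operatorname{Lef}(f^n)$. So no eigenvalue of $\mathsf A$ is a root of unity.

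\begin{prop}\label{prop:torus}
We have $b=4$ and $\#\Fix(f^n)=\det(I-\mathsf A^n)$ for all $n\ge1$. Moreover $\mathsf A$ is hyperbolic.
\end{prop}

\begin{proof}
Let $\widehat M$ be the cover with deck group $H$, and put $R=\C[H]$. The support of the finitely generated $R$-module $H_*(\widehat M;\C)$ is the set $\Sigma$ of characters $\xi\in(\C^*)^b$ with $H_*(M;\C_\xi)\ne0$. It is an $\mathsf A$-invariant algebraic set. It contains no nontrivial torsion character, since $M_m$ and $M$ have the same homology.

Let $W$ be an irreducible component of $\Sigma$, and let $\Gamma$ be its stabilizer under translations. By theorems of Iitaka \cite{I1,I2}, a closed irreducible subvariety of an algebraic torus with trivial stabilizer is of logarithmic general type, and such a variety has a finite automorphism group. So some power of $\mathsf A$ fixes $W/\Gamma$ pointwise. As $\mathsf A$ has no root of unity as an eigenvalue, $W/\Gamma$ is a single torsion point. Torsion points are then dense in $W$. Hence $\Sigma=\{1\}$, and $H_*(\widehat M;\C)$ is finite-dimensional.

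We now use a duality argument that goes back to Milnor \cite{Mi}. For an $R$-module $N$ of finite dimension, $\operatorname{Ext}^p_R(N,R)$ vanishes if $p\ne b$ and has the dimension of $N$ if $p=b$. Also $H^k(M;R)\cong H_{4-k}(\widehat M;\C)$. The universal coefficient spectral sequence therefore gives
\[
\dim H_k(\widehat M;\C)=\dim H_{4-b-k}(\widehat M;\C).
\]

Suppose that $b=3$. Then $\widehat M$ has the homology of a circle, with trivial action of $H$. A lift of $f$ acts on $H_1(\widehat M;\C)$ by a scalar $s$. The Cartan--Leray spectral sequence gives
\[
s\det\mathsf A=\deg f=1,\qquad \operatorname{Lef}(f)=(1-s)\det(I-\mathsf A)=0 .
\]
This is impossible. So $b=4$, the cover $\widehat M$ is acyclic over $\C$, and $\operatorname{Lef}(f^n)=\det(I-\mathsf A^n)$.

Hyperbolicity follows as in \cite{Ma}. Let $\mu$ be the product of the moduli of the eigenvalues outside the unit circle. The sequence $\mu^{-n}|\det(I-\mathsf A^n)|$ is bounded and does not tend to zero, so $\mu=\mu_1$ by \eqref{eq:lef}. An eigenvalue of modulus one would make the lower limit of this sequence zero, contradicting \eqref{eq:lef}.
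\end{proof}

\subsection{The conjugacy}

Since $\mathsf A$ is hyperbolic, a theorem of Franks \cite{Fr} gives a continuous map $\pi:M\to\mathbb T=(H\otimes\R)/H$. It induces the identity on $H$ and satisfies $\pi\circ f=\mathsf A\circ\pi$.

\medskip
\noindent{\bf Periodic points.}
Let $y\in\Fix(\mathsf A^n)$ and $m=\#\Fix(\mathsf A^n)$. Lift $\mathsf A^n$ through multiplication by $m$ on $\mathbb T$, so that the lift fixes a point $\tilde y$ over $y$. The corresponding lift of $f^n$ to $M_m$ has a fixed point. Its image under the lift of $\pi$ differs from $\tilde y$ by an element of $\Fix(\mathsf A^n)$, and this group is killed by $m$. So $y\in\pi(\Fix(f^n))$.

By Proposition \ref{prop:torus}, $\Fix(f^n)$ and $\Fix(\mathsf A^n)$ have the same cardinality. Hence $\pi$ is a bijection between the sets of periodic points. In particular $\pi$ is onto.

\medskip
\noindent{\bf Transitivity.}
The images of the finitely many basic sets are closed and cover the periodic points, so they cover $\mathbb T$. One of them, $\pi(\Lambda)$, has interior. It equals $\mathbb T$, because $\mathsf A$ is transitive.

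Let $x$ be a point of period $n$. The nonempty compact set $\Lambda\cap\pi^{-1}(\pi(x))$ is invariant under $f^n$, so it contains a recurrent point. The closing lemma gives a periodic point $x'\in\Lambda$ whose $f^n$-orbit stays close to this set. Since $\mathsf A$ is expansive, $\pi(x')=\pi(x)$, and so $x'=x$. Thus $\Lambda$ contains all periodic points. It is the only basic set, and $f$ is transitive.

\medskip
\noindent{\bf Injectivity.}
Suppose that $\pi(x)=\pi(y)$. Take a recurrent pair in the forward limit set of $(x,y)$ under $f\times f$. By the closing lemma it is a limit of periodic pairs, and by expansiveness the two points of each such pair have the same image. So the recurrent pair lies on the diagonal. The same holds in backward time.

The orbits of $x$ and $y$ therefore come arbitrarily close to each other at some positive time and at some negative time. By transitivity, one orbit segment closes both of them up into periodic pseudo-orbits. The shadowing periodic points lie near $x$ and near $y$, and their images stay close for all time. These images coincide, and hence so do the periodic points. Letting the accuracy tend to zero gives $x=y$. So $\pi$ is a homeomorphism.

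\medskip
\noindent{\bf Return to the original manifold.}
The argument applies equally to any further finite cover. So we may take $M$ to be a characteristic cover of the original manifold, to which the original diffeomorphism lifts. This lift and each deck transformation commute with some power of $f$. A homeomorphism of a torus that commutes with a hyperbolic automorphism is affine \cite{Wa}. So $\pi$ conjugates all these maps to affine maps.

The original manifold is thus homeomorphic to the quotient of $\mathbb T$ by a free affine action of a finite group. This quotient is a flat manifold, and the original diffeomorphism is conjugate to a hyperbolic affine automorphism of it. This proves Theorem \ref{thm:main}. \qed

\begin{remark}\label{rem:peak}
The absence of peaks is used only in Lemma \ref{lem:order}. It ensures that each wall, at the time it is enlarged, avoids the supports of all forms not yet controlled. If $\Lambda$ is a peak, then $\overline{W^s(\Lambda)}$ and $\overline{W^u(\Lambda)}$ both contain basic sets of smaller entropy. Enlarging the metric along either one destroys the bound in Proposition \ref{prop:metric}(4). We do not know how to overcome this.
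\end{remark}

\medskip
\noindent{\bf Note on Corollary \ref{cor:fw}.} Its first sentence is unconditional. Its second sentence is claimed only under the additional hypothesis in the footnote that follows it: any two comparable basic sets that are neither attractors nor repellers have equal entropy. No other result in the paper depends on the second sentence.

\end{document}
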